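\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\qed{\ \vrule width.1cm height.3cm depth0cm}
\newenvironment{proof}{\noindent{\bf Proof}~}{\hfill\qed\medskip}
\newenvironment{numitem}{\refstepcounter{equation}\begin{enumerate}%
\item[(\theequation)]}{\end{enumerate}}

\def\Rset{{\mathbb R}}
\def\Zset{{\mathbb Z}}
\def\Cset{{\mathbb C}}
\def\conv{{\rm conv}}
\def\eps{\varepsilon}

\begin{document}

\title{Membranes, rings of pies, and triangulations\\
without flips in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\bf Abstract.} \small
We show that for every $d\ge4$, some set of more than $d+1$ points in general
position in $\Rset^d$ has a triangulation to which no bistellar flip applies.
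Thus the flip graph of a 4-dimensional point set can be disconnected, and the
generalized Baues problem for triangulations has a negative answer in
dimension~4. (The earlier disconnected flip graphs, due to Santos, start in
dimension~5, and in dimension~6 for points in general position.)
\smallskip

{\em Keywords}\,: triangulation, bistellar flip, flip graph, membrane,
generalized Baues problem
\smallskip

{\em MSC Subject Classification}\, 52B11, 52C22, 68U05
\end{quote}

\section{Introduction} \label{sec:intr}

Our subject is the question of whether all triangulations of a point set can
be reached from one another by local changes. Let $A\subset\Rset^d$ be a
finite set of at least $d+2$ points in \emph{general position}, which means
that no $d+1$ of them lie in a hyperplane. A \emph{triangulation} of $A$ is a
geometric simplicial complex with vertices in $A$ whose union is $\conv(A)$.
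We identify it with the collection of vertex sets of its $d$-simplices.
\smallskip

\noindent\textbf{Definition.} ~A set $Z$ of $d+2$ points spanning $\Rset^d$
has one affine dependence, up to a factor. Let $Z^+$ and $Z^-$ consist of the
points with positive and negative coefficients, respectively, and put
$T^\pm(Z):=\{Z-y\colon y\in Z^\pm\}$. If $Z\subseteq A$ and a triangulation
$T$ of $A$ includes one of $T^+(Z),T^-(Z)$, then exchanging it for the other
gives a new triangulation. This operation is called a (geometric bistellar)
\emph{flip}. The \emph{flip graph} $G(A)$ has the triangulations of $A$ as
vertices and the flips as edges.
\smallskip

Insertions and removals of vertices are among the flips. The definition extends
to sets that are not in general position; see~\cite{DRS}. By the work of
Gelfand, Kapranov and Zelevinsky~\cite{GKZ}, all regular triangulations of $A$
lie in one component of $G(A)$. For the whole graph, results of
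Lawson~\cite{Law}, Azaola and Santos~\cite{AS}, and Rambau~\cite{Ram} give
the following:
\begin{numitem} \label{eq:positive}
$G(A)$ is connected when $d=2$, when $|A|\le d+4$, and when $A$ lies on the
moment curve.
\end{numitem}

The connectivity question in higher dimensions goes back to the late 1980s
(see~\cite{EPW,Joe} for $d=3$, and the surveys~\cite{Rei,S4}). Negative answers
were found by Santos~\cite{S2,S3,S4}:
\begin{numitem} \label{eq:santos}
a certain set in $\Rset^6$, not in general position, has a triangulation
without flips; and $G(A)$ is disconnected for certain sets in $\Rset^5$, not in
general position, and for a set in general position in $\Rset^6$.
\end{numitem}
Later Liu~\cite{Liu} obtained examples of high dimension among products of two
simplices. In dimension~4, Santos~\cite{S1} constructed arbitrarily large
triangulations with a bounded number of flips. As far as we know, the
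connectivity question has remained open for $d=3$ and $d=4$, and for sets in
general position also for $d=5$. We settle it for $d=4$ and $d=5$, by
producing isolated vertices of the flip graph.

\begin{theorem} \label{tm:main}
For every $d\ge4$, there is a set $A\subset\Zset^d$ of at least $d+2$ points
in general position that has a triangulation without flips. In particular,
$G(A)$ is disconnected.
\end{theorem}

As a consequence, the poset of polyhedral subdivisions of a 4-dimensional point
set can be disconnected as well (Theorem~\ref{tm:baues}). Our construction
involves several sufficiently small parameters, and we do not estimate $|A|$.
The case $d=3$ is not resolved here.

The approach resembles one in the paper of Danilov, Karzanov and
Koshevoy~\cite{DKK} on cubillages of cyclic zonotopes. They carry an
obstruction from one dimension to the next in two steps: a cubillage is lifted
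to a hypersurface, called a \emph{membrane}, and the membrane is thickened into
a layer of prisms, called a \emph{pie}. We apply analogous steps, borrowing these two names, to a 3-dimensional
triangulation (no theorem of~\cite{DKK} is needed for this). To cut a pie into
simplices we use an orientation of edges without cyclic triangles, a device
taken from Santos~\cite{S2,S3}. Three further ingredients exclude all flips:
the pies are very thin compared with the folds of the membrane; each vertex is
pushed in a direction of its own; and many pies are stacked into a closed ring,
so that no pie is the first or the last one.

Section~\ref{sec:flips} gives a local certificate for the absence of flips.
Section~\ref{sec:three} constructs the 3-dimensional object on which everything
rests, a \emph{steered} triangulation of a tetrahedron. In
Section~\ref{sec:ring} we turn it into a triangulation of a 4-polytope.
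Section~\ref{sec:proof} completes the proof of Theorem~\ref{tm:main} and states
two open questions. Section~\ref{sec:baues} deals with subdivisions and with
two more consequences.

\section{Triangulations and locks} \label{sec:flips}

Let $Q$ be a simplicial $d$-polytope and $T$ a finite collection of
$d$-simplices in $\Rset^d$. We say that $T$ \emph{fills} $Q$ if
\begin{numitem} \label{eq:fill}
each facet of $Q$ is a facet of exactly one member of $T$, and any other facet
of a member of $T$ belongs to exactly two members, which lie on opposite sides
of it.
\end{numitem}
In this case $T$ is a triangulation of $Q$. Indeed, the number of simplices
covering a generic point vanishes far from $Q$, changes by one when the point
crosses the boundary of $Q$, and does not change otherwise. So it is 0 outside
and 1 inside $Q$. A collection satisfying~\eqref{eq:fill} and covering generic
points of $Q$ once is a triangulation, by the standard criterion
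in~\cite[Sect.~4.5]{DRS}. Conversely, a triangulation of $Q$ with no additional
vertices on the boundary fills $Q$. Since~\eqref{eq:fill} is a condition on
signs of determinants,
\begin{numitem} \label{eq:move}
$T$ continues to fill $Q$ during any continuous motion of the vertices in which
no simplex degenerates and $Q$ keeps its list of facets.
\end{numitem}

Let $T$ fill $Q$. Two simplices $\sigma,\sigma'\in T$ with a common facet are
called \emph{adjacent}, and their two vertices outside this facet are called
the \emph{tips}. In the affine dependence of $Z:=\sigma\cup\sigma'$ the tips
have nonzero coefficients of the same sign. We always take this sign to be
positive.
\smallskip

\noindent\textbf{Definition.} ~A \emph{lock} for the pair $\sigma,\sigma'$ is a
point $y\in Z^+$ such that $Z-y\notin T$. We call $T$ \emph{locked} if every
adjacent pair has a lock.
\smallskip

The vertices of $T$ need not be in general position here.

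\begin{lemma} \label{lm:lock}
Let $T$ fill a simplicial polytope and be locked. After any sufficiently small
perturbation of its vertex set to a set $A$ in general position, $T$ is a
triangulation of $A$ without flips.
\end{lemma}
\begin{proof}
By~\eqref{eq:move}, $T$ remains a triangulation. Positive coefficients remain
positive, so it remains locked. Suppose that $T^+(Z)\subseteq T$ for some
$Z\subseteq A$ and some choice of sign. If $Z^+=\{y\}$, then $y$ lies inside
the simplex $Z-y$ of $T$, although $y$ is a vertex of $T$. If $Z^+$ has two
points $y,y'$, then $Z-y$ and $Z-y'$ form an adjacent pair without a lock.
\end{proof}

\section{A steered triangulation in dimension 3} \label{sec:three}

Let $\Delta$ be a tetrahedron in $\Rset^3$. Any vector $g$ is uniquely written
as $\sum\beta_x x$ with $\sum\beta_x=0$, where $x$ runs over the vertices of
$\Delta$; we call $\beta_x$ the \emph{coefficient} of $g$ at $x$. We say that
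$g$ \emph{leaves} $\Delta$ \emph{at} a face $F$ if $\beta_x<0$ for some vertex
$x\notin F$. Equivalently, a ray with direction $g$ starting in the relative
interior of $F$ has no further points in $\Delta$.

Let $S$ be a tetrahedron with vertices $u,z_0,z_1,z_2$, and $K$ a triangulation
of $S$ whose other vertices are interior to $S$. The vertices $z_j$ are called
\emph{fixed}. All other vertices of $K$, including $u$, are called
\emph{moving}.
\smallskip

\noindent\textbf{Definition.} ~A \emph{steering} of $K$ consists of an
orientation of the edges between moving vertices in which no triangle of $K$ is
cyclic, a vector $g(v)$ for each moving vertex $v$, where $g(u)=0$, and a
vector $w$ pointing from $u$ into the interior of $S$. The moving vertices of
each tetrahedron $\Delta\in K$ then form a \emph{chain}
$v_1\to\cdots\to v_s$, and we require that
\begin{numitem} \label{eq:steer}
\begin{itemize}
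\item[(i)] $g(v_{j+1})-g(v_j)$ leaves $\Delta$ at the edge $v_jv_{j+1}$, for
$1\le j<s$;
\item[(ii)] $g(v_1)$ leaves $\Delta$ at $v_1$, and $-g(v_s)$ leaves $\Delta$ at
$v_s$; when the vertex in question is $u$, the vector $w$ is taken instead.
\end{itemize}
\end{numitem}

\begin{prop} \label{pr:steer}
There is a triangulation $K$ as above that has a steering.
\end{prop}

The rest of this section is the proof. We start with the following points in a
half-plane with coordinates $(\rho,h)$, $\rho\ge0$:
\begin{gather*}
P_0=(0,0),\quad P_1=(0,3),\quad P_2=(0,6),\\
B_0=(3,0),\quad B_1=(1,1),\quad B_2=(1,3),\quad C=(2,1).
\end{gather*}
Throughout, the index $l$ is taken modulo 3. The triangle $P_0P_2B_0$ has a
triangulation $L$ formed by the triangles $CB_lB_{l+1}$ and $P_lB_lB_{l+1}$
($l=0,1,2$) and $P_{l-1}P_lB_l$ ($l=1,2$). Each cycle $C,B_l,B_{l+1}$ runs
clockwise.

\begin{center}
\begin{tikzpicture}[xscale=1.9,yscale=0.8]
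\coordinate (P0) at (0,0); \coordinate (P1) at (0,3);
\coordinate (P2) at (0,6); \coordinate (B0) at (3,0);
\coordinate (B1) at (1,1); \coordinate (B2) at (1,3);
\coordinate (C) at (2,1);
\draw (P0)--(P2)--(B0)--cycle (B0)--(B1)--(B2)--cycle;
\draw (P0)--(B1)--(P1)--(B2)--(P2) (C)--(B0) (C)--(B1) (C)--(B2);
\node[left] at (P0) {$P_0$}; \node[left] at (P1) {$P_1$};
\node[left] at (P2) {$P_2$}; \node[right] at (B0) {$B_0$};
\node at (0.74,1.1) {$B_1$}; \node at (0.72,3.33) {$B_2$};
\node at (1.68,1.28) {$C$};
\end{tikzpicture}
\end{center}

For a planar point or vector $X=(\rho,h)$, put
$X[\varphi]:=(\rho\cos\varphi,\rho\sin\varphi,h)$, and let
$t[\varphi]:=(-\sin\varphi,\cos\varphi,0)$. We first choose a small $\eta>0$,
and then a multiple $m$ of 6 that is large in terms of $\eta$. In particular,
$\alpha:=2\pi/m$ is at most $\eta^3$. Let $\eps_k$ be 0 for even $k$ and 1 for
odd $k$. The vertices of $K$ are
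\begin{gather*}
p_l:=P_l[0],\qquad c^k:=C[k\alpha],\qquad
b_l^k:=\bigl(B_l+\eps_k\alpha\eta\,(C-B_l)\bigr)[k\alpha]\qquad(k\in\Zset_m),\\
z_j:=(14,-6)\bigl[(2j+1)\pi/3\bigr]\qquad(j\in\Zset_3),
\end{gather*}
and $u:=p_2$. The tetrahedra of $K$ are listed below. For each
$k=0,\ldots,m-1$, we write $c,b_l$ for $c^k,b_l^k$, write $c',b'_l$ for
$c^{k+1},b_l^{k+1}$, and put $j:=\lfloor 3k/m\rfloor$.
$$
\begin{array}{r|l|l|l|l}
\mbox{type}&\mbox{chain}&\mbox{fixed vertices}&\mbox{range}&\mbox{tail, head}\\
\hline
1& c\to b_l\to b_{l+1}\to c' && l=0,1,2 & c,\ c'\\
2& b_l\to b_{l+1}\to c'\to b'_{l+1} && l=0,1,2 & b_{l+1},\ b'_{l+1}\\
3& b_l\to c'\to b'_l\to b'_{l+1} && l=0,1,2 & b_l,\ b'_l\\
4& b_l\to p_l\to b_{l+1}\to b'_{l+1} && l=0,1,2 & b_{l+1},\ b'_{l+1}\\
5& b_l\to b'_l\to p_l\to b'_{l+1} && l=0,1,2 & b_l,\ b'_l\\
6& p_{l-1}\to b_l\to b'_l\to p_l && l=1,2 & b_l,\ b'_l\\
7& p_2\to b_0\to b'_0 & z_j && b_0,\ b'_0\\
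8& b_0\to b'_0\to p_0 & z_j && b_0,\ b'_0\\
9& p_2\to b_0 & z_{j-1},z_j & k=jm/3 & z_{j-1},\ z_j\\
10& b_0\to p_0 & z_{j-1},z_j & k=jm/3 & z_{j-1},\ z_j\\
11& p_0 & z_0,z_1,z_2 & \mbox{taken once} &
\end{array}
$$
The last column singles out a directed edge in each tetrahedron of types 1--10,
which we call its \emph{tangential} edge. The chains agree on common edges: all
of them come from the orientation
\begin{gather*}
c\to c',\quad c\to b_l\to c',\quad b_l\to b'_l,\quad b_l\to b_{l+1},\quad
b_l\to b'_{l+1},\\
b_l\to p_l\to b_{l+1},\quad p_0\to p_1\to p_2 .
\end{gather*}
Let $J(\rho,h):=(-h,\rho)$ be the counterclockwise quarter turn. Define
\begin{gather*}
g(c^k):=-2\,t[k\alpha],\qquad
g(b_l^k):=-\Bigl(1+\frac{\eps_k\alpha}{\eta^2}\Bigr)t[k\alpha]
+\eta\,\bigl(J(B_l-C)\bigr)[k\alpha],\\
g(p_0):=\eta\,(3,0,-1),\quad g(p_1):=\eta\,(0,0,-1),\quad g(p_2):=0,\quad
w:=(2,0,-5).
\end{gather*}

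When examining a tetrahedron with a given $k$, we rotate it by $-k\alpha$ about
the vertical axis, write $t:=t[0]$, and identify $X$ with $X[0]$. Then, with
absolute constants in $O(\cdot)$,
\begin{numitem} \label{eq:transv}
in a tetrahedron of types 1--10, the unit vector $E$ of the tangential edge is
$t+O(\eta)$, and the facet opposite to the head is within $O(\eta)$ of a member
of a fixed compact family of triangles transversal to $t$.
\end{numitem}
The family consists of the triangles of $L$ and the triangles $PB_0z$, where
$P\in\{P_0,P_2\}$, $z=(14,-6)[\varphi]$ and $|\varphi|\le\pi/3$. The latter are
transversal to $t$ because the projection of $z$ along $t$ is $(\rho,-6)$ with
$\rho\ge7$, which lies on neither of the lines $P_0B_0$ and $P_2B_0$.

\begin{lemma} \label{lm:K}
$K$ is a triangulation of $S=\conv\{p_2,z_0,z_1,z_2\}$ with no additional
vertices on the boundary.
\end{lemma}
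\begin{proof}
First put each $b_l^k$ at $B_l[k\alpha]$. For a triangle $\Theta$ of $L$,
consider the convex hull of $\Theta[k\alpha]$ and $\Theta[(k+1)\alpha]$. The
segments joining corresponding points of these two triangles are parallel. So
the hull is a truncated prism, a pyramid over a trapezoid, or a tetrahedron.
These polytopes subdivide the pyramid $D$ with apex $p_2$ over the regular
polygon $b_0^0\cdots b_0^{m-1}$. They are triangulated by the tetrahedra of
types 1--3, 4--5 and 6, respectively. The triangulations match, since the
diagonals used in the trapezoids are always $b_lc'$ and $b_lb'_{l+1}$.

The triangles $b_0b'_0z_j$ and $b_0z_{j-1}z_j$ occurring in the table form an
annulus $W$. The central projection from $p_2$ to the plane $h=-6$ maps the
base of $D$ to a regular polygon of circumradius 6, whereas the triangle
$z_0z_1z_2$ has inradius 7. It maps $W$ to a triangulation of the region between
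these two polygons. Hence types 7 and 9 triangulate the part of $S-D$ above
$W$. The plane of each triangle of $W$ meets the vertical axis strictly between
$p_0$ and $p_2$. Therefore the rest of $S$, which is bounded by $W$ and the
bases of $D$ and $S$, is star-shaped with respect to $p_0$. It is triangulated
by types 8, 10 and 11.

Now move the points $b_l^k$ linearly to their true positions.
Property~\eqref{eq:transv} holds during the motion. So no tetrahedron
degenerates, and~\eqref{eq:move} applies.
\end{proof}

\begin{lemma} \label{lm:steer}
The above orientation and vectors form a steering of $K$.
\end{lemma}
\begin{proof}
We divide the requirements in~\eqref{eq:steer} into four groups.
\smallskip

(a) \emph{Requirements decided by the tangential edge.} Let $\Delta$ be of one
of the types 1--10, and let $g=\tau t+O(\eta)$ with $\tau\in\{\pm1,\pm2\}$.
By~\eqref{eq:transv}, $g$ is the sum of $(\tau+O(\eta))E$ and a vector parallel
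to the facet opposite to the head, with coefficients $O(\eta)$. The tangential
edge has length less than 25. Hence
\begin{numitem} \label{eq:rule}
$g$ has a negative coefficient at the head if $\tau<0$, and at the tail if
$\tau>0$.
\end{numitem}
Now $g(v)=\tau_vt+O(\eta)$, where $\tau_v$ is $0$, $-1$, $-2$ for the vertices
of kinds $p$, $b$, $c$, respectively. One reads from the table that:
\begin{itemize}
\item the first vertex of a chain is never the head, and the last one is never
the tail;
\item in types 2--10, no consecutive pair of kind $p\to b$ or $b\to c$ contains
the head, and no consecutive pair of kind $b\to p$ or $c\to b$ contains the
tail.
\end{itemize}
So~\eqref{eq:rule} gives~\eqref{eq:steer}(ii) for all vertices of kinds $b$ and
$c$. It also gives~\eqref{eq:steer}(i) in types 2--10 for all pairs except
those of kind $b\to b$.
\smallskip

(b) \emph{The three pairs in type 1, the pair $b_l\to b_{l+1}$ in type 2, and
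the pair $b'_l\to b'_{l+1}$ in type 3.} Such a pair $x\to y$ corresponds to a
side $X\to Y$ of the clockwise cycle $C\to B_l\to B_{l+1}\to C$. Project along
the tangential edge to the $(\rho,h)$-plane, and let $m\to\infty$ with $\eta$
fixed. The image of $\Delta$ tends to the triangle $CB_lB_{l+1}$, and
$$
g(y)-g(x)\ \longrightarrow\ (\tau_y-\tau_x)\,t+\eta J(Y-X).
$$
In type 1 the direction of projection tends to $t$, and in types 2 and 3 we
have $\tau_x=\tau_y$. So the image of $g(y)-g(x)$ tends to $\eta J(Y-X)$. This
vector points strictly to the left of $X\to Y$, while the triangle lies to the
right. Thus $g(y)-g(x)$ leaves $\Delta$ at $xy$ when $m$ is large.
\smallskip

(c) \emph{The pairs $b_l\to b'_l$.} Let $\rho_l>0$ and $\kappa_l$ be the first
coordinates of $B_l$ and $J(B_l-C)$, respectively, and put
$\nu:=\eps_{k+1}-\eps_k\in\{1,-1\}$. As $m\to\infty$,
$$
\frac{b'_l-b_l}{\alpha}\longrightarrow\rho_l\,t+\nu\eta\,(C-B_l),\qquad
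\frac{g(b'_l)-g(b_l)}{\alpha}\longrightarrow
(1,0)+\Bigl(\eta\kappa_l-\frac{\nu}{\eta^2}\Bigr)t.
$$
Project along $b_lb'_l$ to the $(\rho,h)$-plane. In the limit, $t$ is mapped to
$-\nu\eta(C-B_l)/\rho_l$, and so the second vector is mapped to
$$
(1,0)+\frac{1-\nu\kappa_l\eta^3}{\eta\rho_l}\,(C-B_l).
$$
For small $\eta$ its direction is close to that of $C-B_l$. Hence it points
strictly into the angle of the triangle $B_0B_1B_2$ at $B_l$. This angle is the
limit of the image of the union of the dihedral angles at $b_lb'_l$ in the two
adjacent tetrahedra
$$
b_{l-1}\to b_l\to c'\to b'_l\qquad\mbox{and}\qquad
b_l\to c'\to b'_l\to b'_{l+1}.
$$
As $K$ is a triangulation, $g(b'_l)-g(b_l)$ leaves every other tetrahedron
containing the edge $b_lb'_l$ at this edge. In the two displayed tetrahedra
nothing is required, since $b_l$ and $b'_l$ are not consecutive there.
\smallskip

(d) \emph{Chains beginning or ending with some $p_l$.} The vertex $p_1$ is
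first only in type 6 with $l=2$, where $g(p_1)$ has a negative coefficient at
$p_2$. It is last only in type 6 with $l=1$, where $-g(p_1)$ has a negative
coefficient at $p_0$.

The vertex $p_0$ is last in types 8, 10, 11. These tetrahedra lie in the
half-space $h\le0$, and $-g(p_0)$ points out of it. The vertex $p_0$ is first
in type 6 with $l=1$ and in type 11. The former tetrahedra lie in the half-space
$h\ge0$, and $g(p_0)$ points out of it. As for type 11, the ray from $p_0$ with
direction $g(p_0)$ meets the plane $h=-6$ at distance 18 from the axis, hence
outside the triangle $z_0z_1z_2$.

Finally, measure a direction from $u=p_2$ by the ratio of its horizontal length
to its descent. This ratio is $2/5$ for $w$. As $m\to\infty$, it tends to $1/3$
for the directions to the points $b_2^k$, and to $1/2$ for those to the points
$b_0^k$. So $w$ leaves the tetrahedra of type 6 with $l=2$, where $u$ is last.
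Also $w$ points into the interior of the union of the tetrahedra of types 1--6.
Hence it points into the interior of $S$ and leaves the tetrahedra of types 7
and 9, where $u$ is first.
\end{proof}

This proves Proposition~\ref{pr:steer}.
\medskip

\noindent\textbf{Remark 1.} No vector leaves all tetrahedra around an interior
edge. So in any steering, each directed edge $x\to y$ lies in a triangle
$x\to v\to y$. Orientations with this property are the ones used by Santos, and
our types 1--6 are modelled on the orientation of the 24-cell in~\cite{S3}. In
the plane a nonempty set of edges cannot have this property, because it has
more members than it bounds triangles. This is why our method does not reach
$d=3$.

\section{Membranes, pies, and rings} \label{sec:ring}

From now on $K$ is any triangulation with a steering; it stays fixed. Choose
affine coordinates $(r,y)\in\Rset\times\Rset^2$ in which $z_0,z_1,z_2$ lie in
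the plane $r=0$, $u=(1,0)$, and $w$ is a positive multiple of $(-1,0)$.
Rescaling $w$, we may assume that $w=(-1,0)$. The origin is then interior to
the triangle $z_0z_1z_2$, and the first coordinate $r_v$ of each moving vertex
$v$ is positive.

We regard $\Rset^3=\Rset\times\Rset^2$ as a hyperplane in
$\Rset^4=\Cset\times\Rset^2$, with the normal vector $e:=(\sqrt{-1},0)$. Let
$R_\psi$ be the rotation of the factor $\Cset$ through the angle $\psi$. It
fixes each $z_j$.

\subsection{Folded membranes.}
Assign an angle $\theta_v$ to each vertex $v$ of $K$, with $\theta_v=0$ for the
four vertices of $S$. Replacing each $v$ by $R_{\theta_v}v$, we lift $K$ to a
complex in $\Rset^4$, called the \emph{membrane} $M(\theta)$. We say that it is
\emph{folded} if the five vertices of any two adjacent tetrahedra are affinely
independent in $M(\theta)$. Observe that
\begin{numitem} \label{eq:fold}
there are arbitrarily small $\theta$ for which $M(\theta)$ is folded.
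\end{numitem}
Indeed, let $\lambda$ be the affine dependence of five such vertices in $K$.
The determinant testing the independence of their lifts is analytic in
$\theta$, and its linear part is a nonzero multiple of
$\sum\lambda_vr_v\theta_v$. The vertices of $S$ are independent, so
$\lambda_v\ne0$ for some interior vertex $v$. Thus each of these finitely many
determinants is nonzero on an open dense set.

\subsection{Pies and the ring.}
Let $N$ be a large even number and $\delta:=2\pi/N$. Each moving vertex $v$ gets
$N$ \emph{copies}
$$
v_i:=R_{i\delta+\theta_v}\bigl(v+\eps_i\,\delta\,r_v\,g(v)\bigr),
\qquad i\in\Zset_N .
$$
A fixed vertex is its own only copy. The points $u_i$ form a regular polygon.
This polygon and the triangle $z_0z_1z_2$ lie in complementary planes, and the
origin is interior to both. So their convex hull $Q$ is a simplicial
4-polytope, with the facets $\{u_i,u_{i+1},z_{j-1},z_j\}$.
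\smallskip

\noindent\textbf{Definition.} ~Let $i\in\Zset_N$ and $\Delta\in K$. List the
moving vertices of $\Delta$ as $x^1,\ldots,x^s$, in the order of the chain if
$i$ is even, and in the reverse order if $i$ is odd. For $q=1,\ldots,s$, form
the set
\begin{equation} \label{eq:simplex}
\{x^1_{i+1},\ldots,x^q_{i+1},\ x^q_i,\ldots,x^s_i\}\ \cup\
\{\mbox{fixed vertices of }\Delta\}.
\end{equation}
The \emph{pie} $\Pi_i$ is the collection of these sets over all $\Delta$ and
$q$. The \emph{ring} is $T:=\Pi_0\cup\cdots\cup\Pi_{N-1}$.
\smallskip

So within $\Pi_i$ the moving vertices of $\Delta$ step, one at a time, from
their $i$-th copies to their $(i+1)$-th copies. The set~\eqref{eq:simplex}
records the step of $x^q$. It contains two copies of $x^q$ and one copy of each
other vertex of $\Delta$. Its facets are of two sorts.

A \emph{side facet} is obtained by omitting a point other than
$x^q_i,x^q_{i+1}$. It lies over a triangle of $K$, and it is determined by this
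triangle, by $x^q$ and by $i$. If the triangle is interior, the side facet
belongs to exactly two members of $T$, one for each tetrahedron containing the
triangle. Otherwise the triangle is $uz_{j-1}z_j$. Then the side facet is a
facet of $Q$ and belongs to one member of $T$. All facets of $Q$ arise in this
way.

A \emph{cross facet} is obtained by omitting $x^q_i$ or $x^q_{i+1}$. It consists
of one copy $a^\ast$ of each vertex $a$ of $\Delta$. It belongs to exactly two
members of $T$, which record successive steps in $\Delta$: a step of some
vertex $v$ from $v^-$ to $v^\ast$, and then a step of some vertex $x$ from
$x^\ast$ to $x^+$. The tips are $v^-$ and $x^+$. If the two steps are in the
same pie, then $v$ and $x$ are neighbours in the chain. Otherwise $v=x$, and
this vertex is an end of the chain. In both cases
\begin{numitem} \label{eq:nonedge}
no member of $T$ contains both tips $v^-$ and $x^+$.
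\end{numitem}
Indeed, in the first case the tips are $v_i$ and $x_{i+1}$, where $v$ steps
before $x$ in $\Pi_i$. In the second case they are $v_{i-1}$ and $v_{i+1}$.

The ring is invariant under $R_{2\delta}$. So it suffices to examine the pies
$\Pi_0,\Pi_1,\Pi_2$, which give a finite list of simplices and adjacent pairs
not depending on $N$. For a fixed $i$, the formula for $v_i$ implies that
\begin{equation} \label{eq:limit}
v_i\longrightarrow v\quad\mbox{and}\quad
\frac{v_{i+1}-v_i}{\delta r_v}\longrightarrow e+(-1)^i g(v)
\qquad\mbox{as }(\theta,\delta)\to0 .
\end{equation}

\begin{lemma} \label{lm:fill}
If $\theta$ and $\delta$ are small enough, then $T$ fills $Q$.
\end{lemma}
\begin{proof}
We use~\eqref{eq:limit}. Four points of the set~\eqref{eq:simplex} tend to the
vertices of $\Delta$, and the direction of the step tends to a direction
transversal to $\Rset^3$. So the set spans a 4-simplex. The incidences required
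in~\eqref{eq:fill} were established above, and it remains to compare sides.

The hyperplane of a cross facet tends to $\Rset^3$. The limit directions of
$v^--v^\ast$ and $x^+-x^\ast$ have a negative and a positive $e$-component,
respectively. So the tips lie on opposite sides.

The hyperplane of a side facet over an interior triangle $\Theta$ tends to the
hyperplane through $\Theta$ parallel to a vector $e\pm g(v)$. The latter meets
$\Rset^3$ in the plane of $\Theta$. The tips tend to two vertices of $K$ that
are strictly separated by this plane.
\end{proof}

\section{Absence of flips} \label{sec:proof}

Theorem~\ref{tm:main} is obtained from the two lemmas below. The first one
concerns the ring, and the second one raises the dimension.

\begin{lemma} \label{lm:four}
Let $\theta$ be small enough and let $M(\theta)$ be folded. Then the ring $T$
is locked for all sufficiently large even $N$.
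\end{lemma}

\begin{lemma} \label{lm:up}
Suppose that a set $A\subset\Rset^d$ in general position has a triangulation
without flips. Then some locked collection with $|A|+1$ vertices fills a
simplicial $(d+1)$-polytope.
\end{lemma}

Indeed, Proposition~\ref{pr:steer}, property~\eqref{eq:fold} and
Lemmas~\ref{lm:fill} and~\ref{lm:four} give a locked collection filling a
simplicial 4-polytope. Lemma~\ref{lm:lock} turns it into a triangulation
without flips of a set in general position. Applying Lemmas~\ref{lm:up}
and~\ref{lm:lock} alternately, we reach every $d\ge4$. The perturbed points can
be taken rational, and hence integral after scaling. Finally, a set of at least
$d+2$ points in general position has more than one triangulation, since its
secondary polytope has dimension $|A|-d-1>0$ (see~\cite{GKZ}). So $G(A)$ is
disconnected.
\medskip

\noindent\textbf{Proof of Lemma~\ref{lm:four}} ~First consider a pair sharing a
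cross facet over $\Delta$, with $v,x,v^-,x^+$ as in Section~\ref{sec:ring}. By
\eqref{eq:nonedge}, any point of the cross facet with a positive coefficient in
the dependence is a lock. Put
$$
V:=\frac{v^\ast-v^-}{\delta r_v},\qquad X:=\frac{x^+-x^\ast}{\delta r_x}.
$$
Define $Y:=X-V$, except in the case $v=x=u$, where we put
$$
Y:=\frac{u^++u^--2u^\ast}{2(1-\cos\delta)}.
$$
As $(\theta,\delta)\to0$, the vector $Y$ tends to a vector $Y_0\in\Rset^3$. We
determine $Y_0$, using~\eqref{eq:limit} in the first three of the following
cases.
\begin{itemize}
\item Both steps lie in $\Pi_i$. If $i$ is even, then $v\to x$ in the chain and
$Y_0=g(x)-g(v)$. If $i$ is odd, then $x\to v$ and $Y_0=g(v)-g(x)$.
\item $v=x\ne u$, and an odd pie is followed by an even one. Then $v$ is first
in the chain and $Y_0=2g(v)$.
\item $v=x\ne u$, and an even pie is followed by an odd one. Then $v$ is last
in the chain and $Y_0=-2g(v)$.
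\item $v=x=u$. Then $u$ is an end of the chain. The points $u^-,u^\ast,u^+$ are
successive vertices of the regular polygon, so $Y=-u^\ast$ and $Y_0=w$.
\end{itemize}
In each case~\eqref{eq:steer} provides a vertex $a\notin\{v,x\}$ of $\Delta$ at
which $Y_0$ has a negative coefficient. Write
\begin{equation} \label{eq:dep}
Y-\mu V-\sum\nolimits_{b\in\Delta}\beta_b\,b^\ast=0,\qquad\mbox{where}\quad
\sum\nolimits_{b\in\Delta}\beta_b=0 .
\end{equation}
The limit of $V$ is transversal to $\Rset^3$. Hence $\mu$ and the $\beta_b$ are
uniquely determined, and the $\beta_b$ tend to the coefficients of $Y_0$. So
$\beta_a<0$ when $\theta$ and $\delta$ are small. On substituting the
expressions for $Y$ and $V$, equation~\eqref{eq:dep} becomes the affine
dependence of the six points. In it the tip $x^+$ has a positive coefficient,
and $a^\ast$ has the coefficient $-\beta_a>0$. Thus $a^\ast$ is a lock.

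Now fix a small $\theta$ with $M(\theta)$ folded, and let $\delta\to0$. Consider
a pair sharing a side facet. Its six points are copies of the five vertices of
two adjacent tetrahedra of $K$, and one vertex $v$ is represented twice, by
$v_i$ and $v_{i+1}$. The six points tend to five affinely independent vertices
of $M(\theta)$. Therefore the only dependence of the limit configuration is the
one expressing that the limits of $v_i$ and $v_{i+1}$ coincide. By continuity,
$v_i$ and $v_{i+1}$ have nonzero coefficients of opposite signs when $\delta$
is small. Let $y$ be the one with the positive coefficient. The remaining five
points are copies of five distinct vertices of $K$, so they do not form a
member of $T$. Thus $y$ is a lock. \hfill\qed
\medskip

\noindent\textbf{Proof of Lemma~\ref{lm:up}} ~Let $T$ be the given
triangulation. It uses all points of $A$, since an unused point could be
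inserted by a flip. We apply the standard \emph{one-point suspension}
(see~\cite[Ch.~4]{DRS}). Place $A$ in $\Rset^d\times\{0\}$, choose a vertex $v$
of $\conv(A)$, and replace it by the two points $v'=(v,1)$ and $v''=(v,-1)$.
Replace each simplex $\sigma\in T$ by $(\sigma-v)\cup\{v',v''\}$ if
$v\in\sigma$, and by the two simplices $\sigma\cup\{v'\}$ and
$\sigma\cup\{v''\}$ otherwise. This gives a triangulation $T'$ of the new point
set. The facets of its convex hull arise from those of $\conv(A)$ by the same
rule, so $T'$ fills a simplicial polytope.

Let $Z'$ be the union of an adjacent pair in $T'$. It contains at least one of
$v',v''$. Suppose it contains only one, say $v'$, and put $Z:=Z'-v'$. The
dependence of $Z'$ is that of $Z$. As $T$ has no flips, there is $y\in Z^+$ with
$Z-y\notin T$. Then $Z'-y\notin T'$, so $y$ is a lock.

Suppose that $Z'$ contains both, and put $Z:=(Z'-\{v',v''\})\cup\{v\}$. The
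dependence of $Z'$ is obtained from that of $Z$ by dividing the coefficient of
$v$ equally between $v'$ and $v''$. Again take $y\in Z^+$ with $Z-y\notin T$.
If $y\ne v$, then $y$ is a lock. If $y=v$, then $v'$ is a lock. \hfill\qed
\medskip

Two questions are left open by our construction. The first is the remaining
case of the connectivity problem (cf. Remark~1):
\begin{description}
\item[$(O1)$]: Is $G(A)$ connected for every finite $A\subset\Rset^3$?
\end{description}
The second arises because most vertices of the ring are interior to $Q$:
\begin{description}
\item[$(O2)$]: Can $G(A)$ be disconnected when $A$ is the vertex set of a
4-polytope?
\end{description}

\section{Subdivisions} \label{sec:baues}

Let $A\subset\Rset^d$ be in general position. A \emph{subdivision} of $A$ is a
collection of subsets of $A$, called \emph{cells}, whose convex hulls are
distinct $d$-polytopes that meet face to face and cover $\conv(A)$. It
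\emph{refines} another subdivision if each of its cells is a subset of a cell of
the other. The subdivisions different from $\{A\}$, ordered by refinement, form
the \emph{Baues poset} of $A$. Its minimal elements are the triangulations.

The generalized Baues problem of Billera, Kapranov and Sturmfels~\cite{BKS}, in
the case of triangulations, asks whether this poset has the homotopy type of a
sphere of dimension $|A|-d-2$; see~\cite{Rei}. Santos~\cite{S4} gave a negative
answer in dimension~6, using the close relation between flips and subdivisions
for sets in general position. The same relation yields the following.

\begin{theorem} \label{tm:baues}
For every $d\ge4$, there is a set $A\subset\Rset^d$ in general position with
$|A|\ge d+3$ whose Baues poset is disconnected and has an isolated element.
\end{theorem}
\begin{proof}
Among the sets as in Theorem~\ref{tm:main}, take one, $A$, of the smallest
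size, and let $T$ be a triangulation of $A$ without flips. Both triangulations
of a set of $d+2$ points admit a flip, so $|A|\ge d+3$. Suppose that $T$ refines
a subdivision different from $T$ and from $\{A\}$. That subdivision has a cell
$B$ with $d+2\le|B|<|A|$. The simplices of $T$ included in $B$ form a
triangulation of $B$, which has a flip by the minimality of $A$. By the
definition of a flip, this is also a flip of $T$, a contradiction. So $T$ is
comparable with no other element of the Baues poset. Other elements exist,
since $A$ has more than one triangulation.
\end{proof}

Two more consequences conclude the paper.
\smallskip

1) The number of isolated vertices of $G(A)$ is unbounded for
$A\subset\Rset^4$ in general position. To see this, fix a number $n$ and a
moving neighbour $v$ of $u$ in $K$. For $j=1,\ldots,n$, build the ring with
$\theta_v+2j\delta$ in place of $\theta_v$. This merely renames $v_{i+2j}$ as
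$v_i$, so all $n$ rings have the same vertex set. They are distinct, because
they join $u_0$ to different sets of copies of $v$. The limits used in
Lemmas~\ref{lm:fill} and~\ref{lm:four} do not depend on $j$. So for large $N$
all $n$ rings fill $Q$ and are locked, and one perturbation in
Lemma~\ref{lm:lock} serves them all.
\smallskip

2) The perturbation in Lemma~\ref{lm:lock} can be chosen so that no $d+2$
points lie on a sphere. Then $A$ has a unique Delaunay triangulation. It is
regular, so it admits a flip and differs from our triangulation. Both use all
points of $A$. Thus for $d\ge4$, no flipping algorithm can convert every
triangulation into the Delaunay one, even if it may perform flips in both
directions and may temporarily remove vertices.

\end{document}
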